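\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Fi}{\mathcal{F}}
\newcommand{\Gi}{\mathcal{G}}
\newcommand{\Ti}{\mathcal{T}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\title{Exchangeable arrays, Chinese restaurants, ultrametricity:\\ A classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Panchenko's theorem states that a positive semi-definite exchangeable array which satisfies the Ghirlanda--Guerra identities is ultrametric. Our first main result is that the tree structure does not require positivity when the entries have no atom. For any such array, with values in any standard Borel space, the level sets are the mergers of a Bolthausen--Sznitman coalescent.

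This is one case of a two-parameter classification. We consider exchangeable colourings of the pairs of integers in which, given all the pairs observed so far, every row is continued according to the $(\alpha,\theta)$ Chinese restaurant rule. No metric, tree or Markov structure is assumed. A phase transition occurs at $\alpha+\theta=1$. Above this line such colourings always exist, but they are neither unique nor tree-like. Below it they exist only when $\alpha=0$ or $\theta/\alpha$ is a positive integer. For these parameters, up to and including the line, the colouring is unique in law and is the genealogy of an exchangeable coalescent.

We obtain a common predictive characterization of the Bolthausen--Sznitman coalescent and of the trees sampled from the Brownian and stable continuum trees, together with an explicit family of trees that interpolates between them.
\end{abstract}

\noindent\emph{MSC.} Primary 60G09; secondary 60J90, 60C05, 82B44.

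\noindent\emph{Keywords.} Exchangeable coalescents, ultrametricity, Ghirlanda--Guerra identities, stable trees, sufficientness postulate.

\section{Introduction}

\subsection{Genealogies and colourings of pairs}

The genealogy of a sample $[n]=\{1,\dots,n\}$ is a rooted tree with leaf set $[n]$. When the individuals of an infinite sample play symmetric roles, the possible genealogies are well understood. Foutel-Rodier, Lambert and Schertzer \cite{FLS} extended the theorems of Kingman \cite{Kingman} and Gnedin \cite{Gnedin} by showing that every exchangeable coalescent is a paintbox based on a random nested interval-partition, or comb. Related representations are given in \cite{FHP,Gufler}.

These results take the tree structure as a hypothesis, and they apply equally to all laws. Particular laws are usually singled out by a further Markov assumption, either on the mergers \cite{Pitman99,Sagitov} or on the splits \cite{HPW}. In this paper we ask when the tree structure is a \emph{consequence} of the way a sample grows. We find that one elementary prediction rule forces both the existence of a tree and its law.

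To pose the question we need a class of objects in which trees are not built in. A \emph{colouring} $R$ is a partition of the set of unordered pairs of distinct elements of $\N=\{1,2,\dots\}$. Its blocks are called \emph{colours}, and $R_{ij}$ is the colour of $\{i,j\}$. Any symmetric array defines a colouring through its level sets. We write $R^n$ for the restriction of $R$ to the pairs of $[n]$, and $\Fi_n$ for the $\sigma$-field that it generates. A random colouring is \emph{exchangeable} if its law is invariant under the finite permutations of $\N$.

\begin{definition}
A rooted tree with leaf set $[n]$ induces a colouring, in which the colour of $\{i,j\}$ is the most recent common ancestor of $i$ and $j$. A colouring $R$ is \emph{genealogical} if every $R^n$ is induced by a tree.
\end{definition}

The internal vertices of our trees have at least two children, so that the tree can be recovered from the colouring. A triangle whose three sides have different colours is called \emph{rainbow}. A genealogical colouring has no rainbow triangle. This is the form taken by ultrametricity when the values of the array are not ordered.

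\subsection{The Ghirlanda--Guerra identities without positivity}

Let $(Q_{ij})_{i\ne j}$ be a symmetric exchangeable array with values in a standard Borel space, and let $\zeta$ be the law of $Q_{12}$. The array satisfies the \emph{Ghirlanda--Guerra identities} \cite{GG} if for all $n\ge2$,
\begin{equation}\label{eq:GG}
\Pb\big(Q_{1,n+1}\in\cdot \mid (Q_{ij})_{i<j\le n}\big)=\frac1n\Big(\zeta+\sum_{j=2}^n\delta_{Q_{1j}}\Big).
\end{equation}
Panchenko \cite{Pan13} proved the Parisi ultrametricity conjecture by showing that \eqref{eq:GG} implies ultrametricity when the $Q_{ij}$ are the scalar products of a sample from a random measure on the unit ball of a Hilbert space. The array is then that of a Ruelle cascade, whose genealogy is described by the Bolthausen--Sznitman coalescent \cite{BS,PanBook}.

The Hilbert structure is used in an essential way in \cite{Pan13}, where the final step compares the barycentres of three large groups of points. It is also assumed in the earlier results \cite{AA,Pan10} on arrays with finitely many values. The argument of \cite{PRT} relies instead on an additional hypothesis, overlap equivalence. Our first result shows that, in the absence of atoms, \eqref{eq:GG} is sufficient by itself.

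Recall that the Bolthausen--Sznitman coalescent is the $\Lambda$-coalescent in which any $k$ of $b$ blocks merge at rate $(k-2)!\,(b-k)!/(b-1)!$.

\begin{theorem}\label{th:GG}
Let $(Q_{ij})$ be a symmetric exchangeable array satisfying \eqref{eq:GG}, and suppose that $\zeta$ has no atom. There is a Bolthausen--Sznitman coalescent, which is a measurable function of the array, whose pairwise coalescence times $(\tau_{ij})$ satisfy a.s.
\[
Q_{ij}=Q_{kl}\iff \tau_{ij}=\tau_{kl}.
\]
\end{theorem}

The array $(e^{-\tau_{ij}})$, with unit diagonal, is positive semi-definite. A Hilbert structure is therefore part of the conclusion of the theorem.

\subsection{Classification of Chinese restaurant colourings}

When $\zeta$ has no atom, \eqref{eq:GG} says that each row is continued according to the Chinese restaurant rule with parameters $(0,1)$. We now allow all the parameters of Pitman's family \cite{PitmanCSP},
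\[
0\le\alpha<1,\qquad \theta>-\alpha,
\]
and these inequalities are assumed throughout. For $i\le n$ and a colour $c$, let $d_n(i,c)$ be the number of $j\in[n]\setminus\{i\}$ with $R_{ij}=c$.

\begin{definition}
An \emph{$(\alpha,\theta)$-colouring} is an exchangeable colouring such that, for all $n\ge2$, all $i\le n$ and every colour $c$ of $R^n$,
\begin{equation}\label{eq:rule}
\Pb(R_{i,n+1}=c\mid\Fi_n)=\frac{(d_n(i,c)-\alpha)_+}{n-1+\theta}.
\end{equation}
\end{definition}

The precise form of the right-hand side is not an additional hypothesis. The \emph{sufficientness postulate} of Johnson asks that the probability of observing a species depend only on the sample size and on the number of times this species has been seen. Zabell \cite{Zabell} showed that a postulate of this kind characterizes the two-parameter family among exchangeable partitions; see \cite{CF,FP} for later developments. For colourings we have the following analogue.

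\begin{proposition}\label{prop:suff}
Let $R$ be an exchangeable colouring whose first row has a.s.\ infinitely many colours, and such that $\Pb(R_{12}=R_{13})>0$. If the left-hand side of \eqref{eq:rule} depends only on $n$ and $d_n(i,c)$, then $R$ is an $(\alpha,\theta)$-colouring for some $(\alpha,\theta)$.
\end{proposition}

A single row can follow the Chinese restaurant rule for any value of the parameters. In a colouring, however, each pair belongs to two rows, and it is not clear that all the rows can follow the rule at once. Define
\[
\Ti=\{(0,\theta):0<\theta\le1\}\ \cup\ \bigcup_{L\in\N}\Big\{(\alpha,L\alpha):0<\alpha\le\frac1{L+1}\Big\}.
\]
This is a fan of segments joining the origin to the line $\alpha+\theta=1$. The following theorem is our main result.

\begin{theorem}\label{th:main}
\leavevmode
\begin{enumerate}
\item[\rm(i)] An $(\alpha,\theta)$-colouring exists if and only if $(\alpha,\theta)\in\Ti$ or $\alpha+\theta\ge1$.
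\item[\rm(ii)] If $(\alpha,\theta)\in\Ti$, the $(\alpha,\theta)$-colouring is unique in law and is a.s.\ genealogical.
\item[\rm(iii)] If $(\alpha,\theta)\notin\Ti$, every $(\alpha,\theta)$-colouring a.s.\ contains a rainbow triangle. If $\alpha+\theta>1$, there are $(\alpha,\theta)$-colourings with different laws.
\end{enumerate}
\end{theorem}

The Ghirlanda--Guerra identities lie exactly on the critical line. If $\zeta$ were given any weight $\theta>1$ in \eqref{eq:GG}, with the corresponding normalization, atomless solutions would still exist but none of them would be a tree.

\subsection{The genealogical solutions}

Set $\kappa=1-\theta$. For $(\alpha,\theta)\in\Ti$ define a measure of mass $\theta$ on $[\kappa,1]$ by
\begin{equation}\label{eq:lambda}
\lambda=\text{Lebesgue measure on }[\kappa,1]\quad\text{if }\alpha=0,\qquad
\lambda=\alpha\sum_{j=1}^{\theta/\alpha}\delta_{1-j\alpha}\quad\text{if }\alpha>0.
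\end{equation}
We grow a sequence of trees whose vertices carry marks. Each tree is planted, that is, attached by an extra edge to a root with mark $\kappa$, and the leaves have mark $1$. The first tree is one edge from the root to the leaf $1$.

\paragraph{Growth rule.} Give weight $\lambda([s,t])$ to an edge whose endpoints have marks $s\le t$. Give weight $(k-1)m-\alpha$ to an internal vertex with mark $m$ and $k$ children. Choose an edge or a vertex proportionally to its weight. If a vertex is chosen, attach the next leaf to it. If an edge is chosen, subdivide it by a new vertex, with mark drawn from the normalized restriction of $\lambda$ to $[s,t]$, and attach the next leaf to this vertex.

\medskip
In Proposition~\ref{prop:index} we associate to each colour $c$ a number $m(c)$, its \emph{index}, which is a measurable function of the colouring.

\begin{theorem}\label{th:law}
Let $R$ be an $(\alpha,\theta)$-colouring with $(\alpha,\theta)\in\Ti$. The trees that induce $(R^n)_{n\ge1}$, with internal vertices marked by their indices, follow the growth rule. The probability that the $n$-th tree is a given tree, whose internal vertices $v$ have $k_v$ children and marks in $\mathrm dm_v$, is
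\begin{equation}\label{eq:law}
\frac1{\theta(\theta+1)\cdots(\theta+n-2)}\prod_v\Big(\lambda(\mathrm dm_v)\prod_{j=1}^{k_v-2}(jm_v-\alpha)\Big)
\end{equation}
if the marks are non-decreasing away from the root, and is zero otherwise.
\end{theorem}

When $\theta=\alpha$ all the internal marks equal $1-\alpha$. Put $a=1/(1-\alpha)$. After multiplication by $a$, every edge has weight $a-1$ and a vertex with $k$ children has weight $k-a$. This is Marchal's algorithm \cite{Marchal}, which generates the trees spanned by independent leaves of the stable L\'evy tree of index $a$ \cite{DLG}. We thus obtain the following characterization.

\begin{corollary}
For $0<\alpha\le1/2$, the only $(\alpha,\alpha)$-colouring is the one induced by sampling leaves from the stable tree of index $1/(1-\alpha)$. In particular, the only $(1/2,1/2)$-colouring is induced by uniform binary trees, that is, by sampling from the Brownian continuum random tree.
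\end{corollary}

\begin{remark}
Haas, Pitman and Winkel \cite{HPW} showed that the spinal partitions of a stable tree, which correspond to one row of our colourings, have Poisson--Dirichlet laws. They also characterized stable trees among self-similar fragmentation trees by invariance under re-rooting. Here neither a branching property nor a tree is assumed.

For $\theta=L\alpha$, each line of descent crosses $L$ layers with different branching indices. As $L\to\infty$ with $\alpha=1/(L+1)$, the law \eqref{eq:law} converges to the law with parameters $(0,1)$. The critical points of $\Ti$ therefore lead from the Brownian tree to the Bolthausen--Sznitman coalescent.
\end{remark}

\begin{remark}[Combs]
For $(\alpha,\theta)\in\Ti$, let the distance between $i$ and $j$ be the asymptotic frequency of the descendants of their most recent common ancestor. This is an exchangeable ultrametric on $\N$, and its coalescent has the colours of $R$ as mergers. By the representation theorem of \cite{FLS}, $R$ is then obtained from a paintbox based on a random comb. By Theorem~\ref{th:main}(iii), no $(\alpha,\theta)$-colouring with $(\alpha,\theta)\notin\Ti$ has such a representation.
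\end{remark}

\begin{remark}[What is left open]
Theorem~\ref{th:GG} does not contain the theorem of \cite{Pan13}, which allows $\zeta$ to have atoms. We do not know whether positivity can be removed in the presence of atoms. We also leave open the uniqueness of the non-genealogical colourings on the critical line, that is, when $\alpha+\theta=1$, $\alpha>0$ and $1/\alpha\notin\N$.
\end{remark}

\subsection{Outline}

In Section~\ref{S:index} we study one colour at a time. We show that it is a complete multipartite graph, whose parts grow according to a linear rule governed by its index. Section~\ref{S:rainbow} compares the growth exponents of different colours, and rules out rainbow triangles when $\alpha+\theta<1$.

In Section~\ref{S:law} a moment identity determines the law of the indices. It yields the integrality of $\theta/\alpha$, the critical case and the uniqueness. Section~\ref{S:constr} contains the constructions and the proofs of the three theorems. Proposition~\ref{prop:suff} is proved in Appendix~\ref{app:suff}.

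\section{The index of a colour}\label{S:index}

In Sections~\ref{S:index} to~\ref{S:law}, $R$ is an arbitrary $(\alpha,\theta)$-colouring. The denominator in \eqref{eq:rule} is $n-\kappa$. The aim of this section is to extend \eqref{eq:rule} to larger $\sigma$-fields and to more sets.

Each row of $R$ is an $(\alpha,\theta)$ Chinese restaurant process. Hence the number $K_n$ of colours in a given row of $R^n$ satisfies
\begin{equation}\label{eq:Kn}
\E[K_n]=O(n^\alpha\log n),
\end{equation}
see \cite[Chapter~3]{PitmanCSP}. The logarithm is only needed when $\alpha=0$.

\subsection{Supports and parts}

For a colour $c$, let $N_c(i)=\{j\ne i:R_{ij}=c\}$. The \emph{support} of $c$ is $M_c=\{i:N_c(i)\ne\emptyset\}$.

\begin{lemma}\label{lem:parts}
Almost surely, if $R_{ij}=c$ then $M_c=N_c(i)\cup N_c(j)$. Consequently $M_c$ can be partitioned into \emph{parts}, such that two elements of $M_c$ are joined by the colour $c$ if and only if they lie in different parts.
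\end{lemma}

\begin{proof}
If the first claim fails, there are distinct $i,j,v,v'$ with $R_{ij}=R_{vv'}=c$, $R_{vi}\ne c$ and $R_{vj}\ne c$. For $(i,j,v,v')=(1,2,3,4)$ this has probability zero by \eqref{eq:rule}, because $d_3(3,c)=0$. The same holds for all quadruples by exchangeability. The first claim says that the relation ``$i=j$ or $R_{ij}\ne c$'' is transitive on $M_c$, and the parts are its classes.
\end{proof}

We write $P_c(i)$ for the part of $c$ containing $i\in M_c$, so that $N_c(i)=M_c\setminus P_c(i)$.

\subsection{Tame permutations}

A permutation $\sigma$ of $\N$ is \emph{tame} if $\sigma(j)/j$ is bounded away from $0$ and $\infty$. Let $\Gi_n$ be the $\sigma$-field of the events $\{R\in B\}$, where $B$ is a Borel set of colourings that is invariant under all tame permutations fixing $1,\dots,n$. Then $\Fi_n\subseteq\Gi_n\subseteq\Gi_{n+1}$, and conditionally on $\Gi_n$ the labels larger than $n$ are exchangeable.

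The $\sigma$-field $\Gi_n$ is much larger than $\Fi_n$. It contains every statement about $1,\dots,n$ that does not refer to the labels of the other integers, such as ``there exists $j$ with $R_{1j}=R_{2j}$''. It also contains growth exponents. We show that this extra information does not affect \eqref{eq:rule}.

For $n\ge2$ and a random set $U\subseteq\N$, define the \emph{weight} of $U$ at time $n$ as
\[
w_n(U)=(n-\kappa)\,\Pb(n+1\in U\mid\Gi_n).
\]
Weights are non-negative and additive, and $w_n(\N)=n-\kappa$.

\begin{lemma}\label{lem:tame}
If $c$ is a colour of $R^n$ and $i\in M_c\cap[n]$, then a.s.\ $w_n(N_c(i))=d_n(i,c)-\alpha$.
\end{lemma}

\begin{proof}
We work conditionally on $R^n$. By Lemma~\ref{lem:parts}, $d=d_n(i,c)\ge1$. Let $\varepsilon_j=\ind{n+j\in N_c(i)}$. By \eqref{eq:rule}, the sequence $\varepsilon$ is a P\'olya urn with positive initial weights $d-\alpha$ and $n-1-d+\theta+\alpha$. In particular it has a limiting frequency in $(0,1)$.

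Let $a_1<a_2<\cdots$ be the integers larger than $n$ that belong to $N_c(i)$, and $b_1<b_2<\cdots$ those that do not. Let $R^*$ be the colouring obtained by relabelling $a_l$ as $n+2l-1$ and $b_l$ as $n+2l$. This relabelling is a.s.\ tame. Every event of $\Gi_n$ therefore coincides a.s.\ with an event determined by $R^*$, and it suffices to prove that $R^*$ is independent of $\varepsilon$.

Let $R^*_{p,q}$ be the restriction of $R^*$ to $[n]$ and to the images of $a_1,\dots,a_p,b_1,\dots,b_q$. Condition $\varepsilon$ to begin with a word $x$ made of $p$ ones and $q$ zeros. By exchangeability, the conditional law of $R^*_{p,q}$ depends on $x$ only through $(p,q)$. Call it $\nu_{p,q}$. Under this conditioning $R^*_{p,q}$ is determined by $R^{n+p+q}$, and by \eqref{eq:rule} the next letter of $\varepsilon$ is independent of $R^{n+p+q}$. Hence $\nu_{p+1,q}$ and $\nu_{p,q+1}$ both restrict to $\nu_{p,q}$.

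It follows that $R^*_{p,q}$ has law $\nu_{p,q}$ conditionally on any initial word with at least $p$ ones and at least $q$ zeros. Up to a null set, every cylinder event of $\varepsilon$ is a countable disjoint union of cylinders of this kind. So $R^*_{p,q}$ is independent of $\varepsilon$, for all $p$ and $q$.
\end{proof}

\begin{remark}
The independence of $R^*$ and $\varepsilon$ is a combinatorial counterpart of the invariance under tilting that underlies \cite{Pan13}. Changing the mass of $N_c(i)$ amounts here to interleaving $N_c(i)$ and its complement in another way.
\end{remark}

\subsection{Existence of the index}

\begin{proposition}\label{prop:index}
Almost surely, each colour $c$ has an \emph{index} $m(c)\in[\alpha,1]$ with the following properties. If $c$ is a colour of $R^n$, then $m(c)$ is $\Gi_n$-measurable and, for every part $P$ of $c$ that meets $[n]$,
\begin{equation}\label{eq:weights}
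w_n(P)=|P\cap[n]|-m(c),\qquad w_n(M_c)=|M_c\cap[n]|-m(c)-\alpha.
\end{equation}
If $m(c)=\alpha$, then $c$ has exactly two parts. If $m(c)>\alpha$, then the number of parts that meet $[n]$ is $n^{m(c)+o(1)}$.
\end{proposition}

We call $c$ \emph{binary} in the first case and \emph{multiple} in the second.

\begin{proof}
By exchangeability it is enough to treat $c=R_{12}$. For $n\ge2$ define $m_n$ by $w_n(M_c)=|M_c\cap[n]|-m_n-\alpha$. Subtracting the identity of Lemma~\ref{lem:tame} gives $w_n(P)=|P\cap[n]|-m_n$ for each part $P$ that meets $[n]$. Let $k_n\ge2$ be the number of these parts. The conditional probability that $n+1$ belongs to a new part is
\begin{equation}\label{eq:newpart}
p_n=\Pb(k_{n+1}>k_n\mid\Gi_n)=\frac{(k_n-1)m_n-\alpha}{n-\kappa}.
\end{equation}
Since weights are non-negative, $0\le m_n\le n$ and $m_2\ge\alpha$. The labels $n+1$ and $n+2$ are equally likely to belong to $M_c$ given $\Gi_n$, so that
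\[
\E[w_{n+1}(M_c)\mid\Gi_n]=w_n(M_c)+\Pb(n+1\in M_c\mid\Gi_n).
\]
This says that $(m_n)$ is a $(\Gi_n)$-martingale.

\medskip
\emph{The martingale is bounded by $1$.} Let $y_n$ be the essential supremum of $(m_n-1)_+$, which is finite. If $n+1$ belongs to a new part, this part has weight $1-m_{n+1}$, so $m_{n+1}\le1$. On the event $\{m_n>1\}$ we have $p_n\ge(m_n-1)/(n-\kappa)$, and hence
\[
m_n-1=\E[m_{n+1}-1\mid\Gi_n]\le\Big(1-\frac{m_n-1}{n-\kappa}\Big)y_{n+1}.
\]
If $y_n>0$, this implies $y_{n+1}>0$ and
\begin{equation}\label{eq:blowup}
\frac1{y_{n+1}}\le\frac1{y_n}-\frac1{n-\kappa}.
\end{equation}
Iterating contradicts the divergence of the harmonic series. So $m_n\le1$ for all $n$, and $m_n$ converges a.s.\ and in $L^1$ to a limit $m$.

\medskip
\emph{The martingale is constant.} The martingale $\sum_{j=2}^{n-1}(\ind{k_{j+1}>k_j}-p_j)/k_j$ has second moment at most $\sum_k k^{-2}$, so it converges a.s. If $k_n\to\infty$, this and \eqref{eq:newpart} give $m=\lim\log k_n/\log n$. If $k_n$ has a finite limit $k$, then $\sum p_n<\infty$, which forces $m=\alpha/(k-1)$.

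After a tame permutation, the number of parts that meet $[n]$ lies between $k_{\lfloor n/C\rfloor}$ and $k_{Cn}$ for some integer $C$ and all large $n$. Both expressions for $m$ are thus invariant under the tame permutations that fix $1$ and $2$. So $m$ has a $\Gi_2$-measurable version $m(c)$, and $m_n=\E[m\mid\Gi_n]=m(c)$ for all $n$. This proves \eqref{eq:weights}, and $m(c)=m_2\ge\alpha$.

If $m(c)=\alpha$, then $p_n=0$ as long as $k_n=2$, so there are two parts. If $m(c)>\alpha$, the limit of $k_n$ cannot be finite, and the first expression for $m$ applies.
\end{proof}

\section{Rainbow triangles}\label{S:rainbow}

In this section we show that the multiple colours always fit together as the vertices of a tree, and that all colours are multiple when $\alpha+\theta<1$.

\subsection{A deterministic lemma}

We say that $S\subseteq\N$ is \emph{closed} if $M_e\subseteq S$ whenever $e$ is the colour of a pair of $S$. The next lemma holds for any colouring that satisfies the conclusion of Lemma~\ref{lem:parts}. It is an instance of the correspondence between symbolic ultrametrics and trees \cite{BD}, and we include the short proof.

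\begin{lemma}\label{lem:nested}
Let $S$ be a closed set with no rainbow triangle. Let $b\ne c$ be colours of pairs of $S$ whose supports intersect. Then the support of one of them is contained in a part of the other. If $\N$ has no rainbow triangle, all parts are closed and $R$ is genealogical.
\end{lemma}

\begin{proof}
Take $i\in M_b\cap M_c$, $j\in N_c(i)$ and $l\in N_b(i)$. Then $R_{jl}\in\{b,c\}$, and by symmetry we may assume that $R_{jl}=c$. By Lemma~\ref{lem:parts}, $j\notin M_b$. Let $v\in M_b$. It is joined by the colour $b$ to $i$ or to $l$, and both are joined to $j$ by the colour $c$. So $R_{vj}\in\{b,c\}$, and $R_{vj}=c$ since $j\notin M_b$. Thus $v\in M_c$, and $v$ is in the same part of $c$ as $i$ and $l$.

Now suppose that there is no rainbow triangle. Let $e$ be the colour of a pair inside a part $P$ of $c$. Then $M_c$ is not contained in a part of $e$, so $M_e\subseteq P$. Hence parts are closed. Among the colours of $R^n$, choose $c$ with maximal support. For $i\in M_c\cap[n]$ and $v\in[n]\setminus\{i\}$, the support of $R_{iv}$ meets $M_c$ and is therefore contained in it. So $[n]\subseteq M_c$. We take $c$ as the first branch point of the tree, and repeat the argument in each of its parts.
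\end{proof}

\subsection{Multiple colours}

The next lemma is the key step. A multiple colour $c$ has about $n^{m(c)}$ parts in $[n]$, whereas a row contains only about $n^\alpha$ colours. An integer outside $M_c$ thus has too few colours to give a private one to a positive fraction of the parts.

\begin{lemma}\label{lem:outside}
Almost surely, if $c$ is multiple, $i\in M_c$ and $v\notin M_c$, there exists $j\in N_c(i)$ such that $R_{jv}=R_{iv}$.
\end{lemma}

\begin{proof}
Suppose not. By exchangeability there is $u\in(\alpha,1)$ such that, with positive probability, the statement fails for $i=1$, $c=R_{12}$ and $v=3$, and $m(c)\ge u$. This event belongs to $\Gi_3$. By \eqref{eq:newpart}, conditionally on it, $4$ belongs to a third part of $c$ with positive probability.

For $n\ge4$ and $l\in[n]\setminus\{2,3,4\}$, let $B_n(l)\in\Gi_n$ be the event that, with $c=R_{24}$,
\[
m(c)\ge u,\quad 3\notin M_c,\quad l\in M_c,\quad P_c(l)\cap[n]=\{l\},\quad R_{j3}\ne R_{l3}\ \text{ for all }j\in N_c(l).
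\]
We have just seen that $\Pb(B_4(1))>0$. Moreover $B_{n+1}(1)=B_n(1)\cap\{n+1\notin P_c(1)\}$, and $w_n(P_c(1))\le1-u$ on $B_n(1)$. Therefore, for some $C>0$,
\[
\Pb(B_n(1))\ge\Pb(B_4(1))\prod_{j=4}^{n-1}\Big(1-\frac{1-u}{j-\kappa}\Big)\ge Cn^{u-1}.
\]
If $B_n(l)$ and $B_n(l')$ both hold with $l\ne l'$, then $l'\in N_c(l)$, so $R_{l3}\ne R_{l'3}$. The number of $l$ for which $B_n(l)$ holds is thus at most the number of colours in the third row of $R^n$. By exchangeability, $(n-3)\Pb(B_n(1))\le\E[K_n]$. As $u>\alpha$, this contradicts \eqref{eq:Kn}.
\end{proof}

\begin{proposition}\label{prop:multiple}
Almost surely, the parts of the multiple colours are closed, and a rainbow triangle has at most one multiple colour.
\end{proposition}

\begin{proof}
Let $P$ be a part of a multiple colour $c$. Let $e=R_{ii'}$ with $i,i'\in P$, and let $v\in M_e$. By Lemma~\ref{lem:parts} we may assume that $R_{iv}=e$. If $v\notin M_c$, Lemma~\ref{lem:outside} provides $j\in N_c(i)$ with $R_{jv}=e$. Then $j\in M_e$ although $R_{ji}=R_{ji'}=c\ne e$, which contradicts Lemma~\ref{lem:parts}. So $v\in M_c$, and $v\in P$ because $R_{iv}\ne c$. Thus $P$ is closed.

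Suppose that $\{i,j,l\}$ is rainbow, with $c=R_{ij}$ and $b=R_{il}$ both multiple. By Lemma~\ref{lem:parts}, $j\notin M_b$. Lemma~\ref{lem:outside} applied to $b$ gives $l'\in N_b(i)$ with $R_{l'j}=c$. Then $l'\in P_c(i)$, so $b$ is the colour of a pair of $P_c(i)$. Since this part is closed, it contains $l$. Hence $R_{jl}=c$, a contradiction.
\end{proof}

\subsection{Monotonicity of the index}

\begin{lemma}\label{lem:monotone}
Let $S=\N$ and $s=\kappa$, or let $S$ be a part of a multiple colour $c$ and $s=m(c)$. Almost surely, every colour $e$ of a pair of $S$ satisfies $m(e)\ge\min(s,1)$.
\end{lemma}

\begin{proof}
Suppose not. By exchangeability we may take $e=R_{12}$ and, in the second case, $c=R_{13}$ and $S=P_c(1)$. There are $u<u'<1$ such that the event
\[
B=\{1,2\in S,\ m(e)\le u,\ s\ge u'\}
\]
has positive probability. In the first case put $n_0=2$ and $I_n=[n]$. In the second case put $n_0=3$ and $I_n=[n]\setminus\{3\}$, and include in all events the requirement that $c$ be multiple. Then $B\in\Gi_{n_0}$.

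The event $A_n=\{I_n\subseteq S,\ s\ge u'\}$ is invariant under the permutations of $I_n$. On $A_j$ we have $w_j(S)=|I_j|-s$, so
\[
\Pb(A_n)\le\prod_{j=n_0}^{n-1}\frac{|I_j|-u'}{j-\kappa}.
\]
For $l\in I_n$, let $A_n(l)$ be the event that $A_n$ holds, that all the pairs of $I_n$ containing $l$ have the same colour, and that no other pair of $I_n$ has this colour. When $|I_n|\ge3$ these events are disjoint, and they are equally likely. Hence $\Pb(A_n(2))\le\Pb(A_n)/|I_n|$.

On the other hand $P_e(1)\subseteq S$ on $B$, because $S$ is closed. So $A_n(2)$ holds as soon as $B$ holds and $n_0+1,\dots,n$ all belong to $P_e(1)$. By \eqref{eq:weights},
\[
\Pb(A_n(2))\ge\Pb(B)\prod_{j=n_0}^{n-1}\frac{|I_j|-1-u}{j-\kappa}.
\]
The two displays give $\Pb(A_n(2))\ge Cn^{-1+u'-u}\,\Pb(A_n)$ for some $C>0$, which is a contradiction for large $n$.
\end{proof}

The comparison of a power law with the trivial bound $1/n$ is in the spirit of the duplication argument of \cite{Pan13}.

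\begin{corollary}\label{cor:sub}
Almost surely the following holds.
\begin{enumerate}
\item[\rm(i)] Inside a part of a multiple colour $c$, all colours have index at least $m(c)$, and there is no rainbow triangle.
\item[\rm(ii)] If $\alpha+\theta<1$, or if $(\alpha,\theta)=(0,1)$, there is no rainbow triangle.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:multiple}, a rainbow triangle has a binary colour. Lemma~\ref{lem:monotone} then gives (i). If $\alpha+\theta<1$, then $\kappa>\alpha$ and the same lemma shows that there is no binary colour.

Let $(\alpha,\theta)=(0,1)$. If $c=R_{12}$ is binary, \eqref{eq:weights} gives $w_2(M_c)=2=w_2(\N)$. So a.s.\ $3\in M_c$, and $\{1,2,3\}$ is not rainbow by Lemma~\ref{lem:parts}.
\end{proof}

\section{The law of the indices}\label{S:law}

We now determine the index of a new colour, given the position of the new leaf in the tree. The idea is to compute in two ways the probability that, among several new leaves attached along the same edge, the first one is attached closest to the root.

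\subsection{A moment identity}

We first describe the set of integers that are attached along one edge. Fix $n\ge2$ and $i\le n$. Choose a set $S$ and a number $s$ in one of the following ways:
\begin{itemize}
\item $S=P_c(i)$ and $s=m(c)$, where $c$ is a multiple colour of $R^n$ with $i\in M_c$;
\item if $R$ a.s.\ has no rainbow triangle, the same with $c$ binary, or $S=\N$ and $s=\kappa$.
\end{itemize}
By the previous section, $S$ is closed and has no rainbow triangle. Next choose either $T=\{i\}$ and $t=1-\alpha$, or $T=M_b$ and $t=m(b)$, where $b$ is a colour of $R^n$ with $i\in M_b\subseteq S$. All choices are made in a $\Gi_n$-measurable way.

We call $\Gamma=S\setminus T$ a \emph{gap} if it does not meet $[n]$. By \eqref{eq:weights}, for all $n'\ge n$,
\begin{equation}\label{eq:gap}
w_{n'}(\Gamma)=|\Gamma\cap[n']|+w,\qquad\text{where } w=t-s+\alpha.
\end{equation}

\begin{lemma}\label{lem:gap}
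Let $\Gamma$ be a gap with $w>0$, and condition on $\Gi_n$ and on $n+1\in\Gamma$.
\begin{enumerate}
\item[\rm(i)] If $\alpha=0$, then $m(R_{i,n+1})$ is uniform on $[s,t]$.
\item[\rm(ii)] If $\alpha>0$, then $w/\alpha\in\N$ and $m(R_{i,n+1})$ is uniform on $\{s,s+\alpha,\dots,t\}$.
\end{enumerate}
If $R$ a.s.\ has no rainbow triangle, these conclusions also hold for $n=i=1$, $S=\N$, $T=\{1\}$ and $w=\theta$, with no assumption on the sign of $\theta$.
\end{lemma}

\begin{proof}
Let $v\in\Gamma$ and $e=R_{iv}$. Since $S$ is closed, $M_e\subseteq S$. Since $v\notin T$, Lemma~\ref{lem:nested} gives $T\subseteq P_e(i)$. Thus both $N_e(i)$ and $P_e(i)\setminus T$ are contained in $\Gamma$.

Let $D_k$ be the event that $n+1,\dots,n+k$ belong to $\Gamma$ and are joined to $i$ by $k$ different colours. On $D_k$, the supports of these colours are strictly ordered by inclusion. Let $D'_k\subseteq D_k$ be the event that the largest support is that of $e=R_{i,n+1}$. Equivalently, $n+2,\dots,n+k$ belong to $P_e(i)$. By exchangeability,
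\begin{equation}\label{eq:onek}
\Pb(D'_k\mid\Gi_n)=\frac1k\,\Pb(D_k\mid\Gi_n).
\end{equation}

We compute both sides step by step. On $D_k$, each of the $k$ sets $N_{R_{i,n+l}}(i)$ contains exactly one element of $[n+k]$, so it has weight $1-\alpha$ at time $n+k$. The event $D_{k+1}$ holds if and only if $n+k+1$ is in $\Gamma$ and outside these sets. By \eqref{eq:gap}, the corresponding weight is
\[
k+w-k(1-\alpha)=w+k\alpha.
\]
Put $Y=t+\alpha-m(e)$. On $D'_k$, the set $P_e(i)\setminus T$ has weight $k-1+Y$ and contains $k-1$ of the sets above. So the weight corresponding to $D'_{k+1}$ is $Y+(k-1)\alpha$. Therefore \eqref{eq:onek}, applied to $k+1$, reads
\begin{equation}\label{eq:moments}
\E\big[Y(Y+\alpha)\cdots(Y+(k-1)\alpha)\big]=\frac{(w+\alpha)\cdots(w+k\alpha)}{k+1},\qquad k\ge0,
\end{equation}
where the expectation is conditional on $\Gi_n$ and $D_1$. This computation only uses weights at times larger than $n$. It is thus also valid in the case $n=1$, where $D_1$ always holds.

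The variable $Y$ is bounded, so \eqref{eq:moments} determines its law. If $\alpha=0$, this law is uniform on $[0,w]$, which proves (i).

Let $\alpha>0$ and $p_k(y)=y(y+\alpha)\cdots(y+k\alpha)$. We have
\[
p_k(y)-p_k(y-\alpha)=(k+1)\alpha\; y(y+\alpha)\cdots(y+(k-1)\alpha).
\]
The $p_k$ and the constants span the polynomials. Hence \eqref{eq:moments} is equivalent to
\begin{equation}\label{eq:poly}
\E[p(Y)-p(Y-\alpha)]=\alpha\,\frac{p(w)-p(0)}{w}
\end{equation}
for every polynomial $p$, where the fraction means $p'(0)$ if $w=0$. The left-hand side is continuous for the uniform norm on a compact interval, and $p\mapsto p'(0)$ is not. So $w\ne0$, and \eqref{eq:poly} extends to all continuous functions. Taking $p(y)=\cos(2\pi y/\alpha)$ shows that $w/\alpha$ is an integer. It is positive since $w>-\alpha$. Finally, the uniform law on $\{\alpha,2\alpha,\dots,w\}$ satisfies \eqref{eq:poly}, so it is the law of $Y$.
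\end{proof}

\subsection{The critical line}

When $\alpha+\theta=1$ and $\alpha>0$, binary colours do occur, and Section~\ref{S:rainbow} does not exclude rainbow triangles. We show that for the parameters in $\Ti$ the other triangles take up all the probability.

\begin{proposition}\label{prop:critical}
If $\alpha=1/(L+1)$ and $\theta=L\alpha$ with $L\in\N$, then a.s.\ there is no rainbow triangle.
\end{proposition}

\begin{proof}
Let $c=R_{12}$ and write $m(c)=1-\alpha X$. If $c$ is binary, then $X=L$. If $c$ is multiple, then $P_c(1)\setminus\{1\}$ is a gap of weight $\alpha X$ at time $2$, and Lemma~\ref{lem:gap} gives $X\in\{0,\dots,L-1\}$. We claim that
\begin{equation}\label{eq:rho}
\Pb(X=0)=0,\qquad\Pb(X=j)\le\frac1L\quad\text{for }1\le j<L.
\end{equation}

Fix $0\le j<L$. Let $D_k$ be the event that $R_{12},\dots,R_{1,k+1}$ are distinct, and set
\[
W=\{v\in P_c(1)\setminus\{1\}:m(R_{1v})=m(c)\},\qquad E_k=D_k\cap\{X=j,\ W\cap[k+1]=\emptyset\}.
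\]
Consider the $k$ events obtained from $E_k$ by giving the role of $2$ to each of $2,\dots,k+1$. They are disjoint. Indeed, if $R_{1v}\ne R_{1v'}$ are both multiple, then $R_{vv'}$ equals one of them by Proposition~\ref{prop:multiple}, say $R_{1v}$, and then $v'\in P_{R_{1v}}(1)$. Hence $\Pb(E_k)\le\Pb(D_k)/k$.

We now bound the weight of $W$ at time $n=k+1$ on $E_k$. The colours that join $1$ to the other elements of $P_c(1)\cap[n]$ have nested supports. Let $T=M_b$ be the largest one, or let $T=\{1\}$ if there is no such element. Then $\Gamma=P_c(1)\setminus T$ is a gap. By Corollary~\ref{cor:sub}(i) and the definition of $E_k$, any $v\in T\setminus\{1\}$ satisfies $m(R_{1v})\ge m(b)>m(c)$. So $W\subseteq\Gamma$, and Lemma~\ref{lem:gap} gives $w_n(W)\le\alpha$. If $j=0$, then $T=\{1\}$ and $w_n(W)\le w_n(\Gamma)=0$.

On $D_k$, the weight corresponding to $D_{k+1}$ is $\theta+k\alpha$. On $E_k$, the weight corresponding to $E_{k+1}$ is thus at least $\theta+k\alpha-w_n(W)$. For $j=0$ we get $\Pb(X=0)\le1/k$. For $j\ge1$ we get
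\[
\frac1k\ge\frac{\Pb(E_k)}{\Pb(D_k)}\ge\Pb(X=j)\prod_{l=1}^{k-1}\frac{\theta+(l-1)\alpha}{\theta+l\alpha}=\Pb(X=j)\,\frac{L}{L+k-1}.
\]
Letting $k\to\infty$ proves \eqref{eq:rho}.

It follows that $\E[X]\ge(L+1)/2$. By \eqref{eq:weights} and \eqref{eq:rule},
\[
\Pb(R_{23}=R_{12}\ne R_{13})=\Pb(3\in P_c(1))=\frac{\alpha\,\E[X]}{1+\theta}\ge\frac{\theta+\alpha}{2(1+\theta)}=\frac12\,\Pb(R_{12}\ne R_{13}).
\]
The same bound holds with $2$ and $3$ exchanged. So on $\{R_{12}\ne R_{13}\}$ we have a.s.\ $R_{23}\in\{R_{12},R_{13}\}$.
\end{proof}

\subsection{Derivation of the growth rule}

\begin{proposition}\label{prop:growth}
Suppose that $R$ a.s.\ has no rainbow triangle. Then $(\alpha,\theta)\in\Ti$, and the trees that induce $(R^n)$, marked by the indices, follow the growth rule.
\end{proposition}

\begin{proof}
By the case $n=1$ of Lemma~\ref{lem:gap}, either $\alpha=0$ or $\theta/\alpha\in\N$, and the support of the law of $m(R_{12})$ contains $\kappa$. Since $m(R_{12})\ge\alpha$, we get $\kappa\ge\alpha$. So $(\alpha,\theta)\in\Ti$. The same lemma shows that $m(R_{12})$ has law $\lambda/\theta$, which is the first step of the growth rule.

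Let $n\ge2$ and assume that the first $n$ trees follow the rule. The $n$-th marked tree is $\Gi_n$-measurable. By the recursive construction in the proof of Lemma~\ref{lem:nested}, $\N\setminus[n]$ is the disjoint union of two kinds of sets.

The first kind corresponds to the internal vertices. For a colour $c$ of $R^n$ with $k$ children, take the union of the parts of $c$ that do not meet $[n]$. Its weight is $(k-1)m(c)-\alpha$. If it contains $n+1$, the new leaf is attached to the vertex $c$.

The second kind corresponds to the edges. For an edge, let $S$ be the corresponding part of its parent vertex, or $S=\N$ for the root edge. Let $T$ be the support of its other endpoint, or $T=\{i\}$ if this endpoint is the leaf $i$. Then $S\setminus T$ is a gap. If it contains $n+1$, the new leaf is attached to a new vertex on this edge. The weight of the gap is $t-s+\alpha$, which equals $\lambda([s,t])$ because $s\le t$ belong to the support of $\lambda$. For a leaf, $t=1-\alpha$ can be replaced by $1$, since $\lambda$ gives no mass to $(1-\alpha,1]$. By Lemma~\ref{lem:gap}, the mark of the new vertex is drawn from the normalized restriction of $\lambda$ to $[s,t]$.

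This is step $n$ of the growth rule.
\end{proof}

\section{Constructions and proofs of the theorems}\label{S:constr}

It remains to construct the colourings. We start with the trees, and use them as building blocks for the other parameters.

\subsection{Colourings built from trees}\label{SS:trees}

We consider a slightly more general growth rule. Let $0\le\kappa<1$, and let $\lambda$ be a measure on $[\kappa,1]$ of mass $1-\kappa$ such that
\begin{equation}\label{eq:unif}
\lambda([m,1])=1-m\quad\text{and}\quad\lambda(\{m\})\le m\qquad\text{for $\lambda$-almost every }m.
\end{equation}
The first condition says that $\lambda$ is, up to reflection, uniformized in the sense of \cite{Gnedin}. We run the growth rule, except that a vertex with mark $m$ and $k$ children has weight $(k-1)m-\lambda(\{m\})$. The measures \eqref{eq:lambda} satisfy \eqref{eq:unif} and give back the original rule.

A \emph{branch} at a vertex $v$ consists of an edge from $v$ to one of its children, together with the subtree of this child.

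\begin{lemma}\label{lem:branch}
A branch with $r$ leaves at a vertex with mark $m$ has total weight $r-m$. The law of the $n$-th tree is given by \eqref{eq:law}, with $\theta=1-\kappa$ and with $\lambda(\{m_v\})$ in place of $\alpha$. In particular it is invariant under the permutations of $[n]$.
\end{lemma}

\begin{proof}
A branch with one leaf has weight $\lambda([m,1])=1-m$. Otherwise its first edge leads to a vertex with some mark $m'$ and $k$ children. This edge has weight $m'-m+\lambda(\{m'\})$ by \eqref{eq:unif}. By induction the total weight of the branch is
\[
\big(m'-m+\lambda(\{m'\})\big)+\big((k-1)m'-\lambda(\{m'\})\big)+(r-km')=r-m.
\]
In particular the whole tree with $n$ leaves has weight $n-\kappa$. A marked tree can be grown in only one way. In this history, the creation of $v$ contributes $\lambda(\mathrm dm_v)$, and its later children contribute $jm_v-\lambda(\{m_v\})$ for $1\le j\le k_v-2$.
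\end{proof}

\paragraph{The case $(\alpha,\theta)\in\Ti$.} Take $\lambda$ as in \eqref{eq:lambda}, and let $R$ be the colouring induced by the trees. It is exchangeable. Let $v$ be an internal vertex of the $n$-th tree, with mark $m$ and $k$ children. If $v$ is not an ancestor of $i$, then $d_n(i,v)=0$ and $R_{i,n+1}\ne v$. Otherwise, $R_{i,n+1}=v$ if and only if the new leaf is attached to $v$, or inside one of the $k-1$ branches at $v$ that do not contain $i$. By Lemma~\ref{lem:branch}, the total weight of these choices is
\[
(k-1)m-\alpha+d_n(i,v)-(k-1)m=d_n(i,v)-\alpha.
\]
This proves \eqref{eq:rule}.

\paragraph{The case $\alpha+\theta=1$ with $\alpha>0$.} Here $\kappa=\alpha$. Let $L\ge0$ be the largest integer such that $(L+1)\alpha<1$. The measure
\[
\lambda=\big(1-(L+1)\alpha\big)\,\delta_\alpha+\alpha\sum_{j=1}^L\delta_{1-j\alpha}
\]
satisfies \eqref{eq:unif}. Let $v$ be the most recent common ancestor of $i$ and $j$. If the mark of $v$ is larger than $\alpha$, we give $\{i,j\}$ the colour $v$. If the mark is $\alpha$, we colour $\{i,j\}$ by the unordered pair of the two branches at $v$ that contain $i$ and $j$. (For $L=0$, a row of this colouring is the fine spinal partition of \cite{HPW}.)

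This colouring is exchangeable. Colours of the first kind satisfy \eqref{eq:rule} by the computation above. Consider a colour $c=\{B,B'\}$ of the second kind. It can join $i$ to $n+1$ only if $i$ is in one of these branches, say $B$. It then does so if and only if the new leaf is attached inside $B'$, which has weight $d_n(i,c)-\alpha$. So \eqref{eq:rule} holds.

\subsection{The case $\alpha+\theta>1$}\label{SS:super}

Here $\kappa<\alpha$. We give two constructions that follow the same pattern, for a parameter $s\in(\kappa,\alpha]$. All the random choices are independent.

First partition $\N$ into \emph{regions} by an $(s,-\kappa)$ Chinese restaurant process. Thus $n+1$ joins a region having $r$ elements in $[n]$ with probability $(r-s)/(n-\kappa)$. Colour the pairs inside each region by an $(\alpha,1-s)$-colouring, using different colours in different regions. Next partition each region into \emph{cells} by an $(\alpha,-s)$ Chinese restaurant process, which for $s=\alpha$ means that the region is a single cell. If $i$ and $j$ are in different regions, colour $\{i,j\}$ by the unordered pair of their cells.

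The result is exchangeable. Let $c$ be a colour of $R^n$ and $d=d_n(i,c)$. If $d=0$, then a.s.\ $R_{i,n+1}\ne c$. If $d\ge1$, then $R_{i,n+1}=c$ requires $n+1$ to join a specific region, with $r$ elements say. Inside this region, it must either be joined to $i$ by the colour $c$, or join a specific cell with $d$ elements. In both cases the probability is
\[
\frac{r-s}{n-\kappa}\cdot\frac{d-\alpha}{r-s}=\frac{d-\alpha}{n-\kappa}.
\]
So we have built an $(\alpha,\theta)$-colouring.

In the first construction we take $s=\alpha$, and use in each region the $(\alpha,1-\alpha)$-colouring of Section~\ref{SS:trees}. The parts of the colours are then regions or branches, so that any two of them are nested or disjoint.

In the second construction we take $\max(\kappa,0)<s<\alpha$ if $\alpha>0$. If $\alpha=0$ we take $s=\kappa/2<0$, in which case there are two regions, given by a symmetric P\'olya urn. In each region we use the $(\alpha,1-s)$-colouring given by the first construction, which has its own subregions. With positive probability, $1,2,3$ are in one region and $4$ is in another, the subregions split $[3]$ into $\{1,2\}$ and $\{3\}$, and the cells split it into $\{1,3\}$ and $\{2\}$. Then $\{1,2\}$ and $\{1,3\}$ are both parts of colours of $R^4$. The two constructions therefore have different laws.

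\subsection{Proofs of Theorems~\ref{th:GG}, \ref{th:main} and~\ref{th:law}}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:law}]
Sections~\ref{SS:trees} and~\ref{SS:super} give existence when $(\alpha,\theta)\in\Ti$ or $\alpha+\theta\ge1$, and non-uniqueness when $\alpha+\theta>1$. If a colouring exists and $\alpha+\theta<1$, it has no rainbow triangle by Corollary~\ref{cor:sub}, so $(\alpha,\theta)\in\Ti$ by Proposition~\ref{prop:growth}. This proves (i).

Let $(\alpha,\theta)\in\Ti$. By Corollary~\ref{cor:sub} and Proposition~\ref{prop:critical} there is no rainbow triangle. Lemma~\ref{lem:nested}, Proposition~\ref{prop:growth} and Lemma~\ref{lem:branch} then give (ii) and Theorem~\ref{th:law}.

Finally, the event that there is no rainbow triangle is invariant under all permutations, so it belongs to every $\Gi_n$. Suppose that it has positive probability. Conditionally on it, $R$ is still exchangeable, and it still satisfies \eqref{eq:rule} by Lemmas~\ref{lem:parts} and~\ref{lem:tame}. Proposition~\ref{prop:growth} then gives $(\alpha,\theta)\in\Ti$. This proves (iii).
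\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:GG}]
Let $R$ be the colouring given by the level sets of $(Q_{ij})$. Since $\zeta$ has no atom, \eqref{eq:GG} implies \eqref{eq:rule} with $(\alpha,\theta)=(0,1)$. By Theorem~\ref{th:law}, $R^n$ is induced by a tree whose law, jointly with the indices, is
\[
\frac1{(n-1)!}\prod_v(k_v-2)!\,m_v^{k_v-2}\,\mathrm dm_v.
\]
Set $\tau_{ij}=-\log m(R_{ij})$, which is a measurable function of the array. In terms of the times $\tau_v=-\log m_v$, the law above becomes
\begin{equation}\label{eq:BS}
\frac1{(n-1)!}\prod_v(k_v-2)!\,e^{-(k_v-1)\tau_v}\,\mathrm d\tau_v.
\end{equation}

We compare this with the Bolthausen--Sznitman coalescent on $[n]$. Along a trajectory, the product of the merger rates $(k-2)!\,(b-k)!/(b-1)!$ telescopes to $\prod_v(k_v-2)!/(n-1)!$. The total jump rate is $b-1$ when there are $b$ blocks, and its integral over time is $\sum_v(k_v-1)\tau_v$. So the trajectory also has law \eqref{eq:BS}, and $(\tau_{ij})$ are the coalescence times of a Bolthausen--Sznitman coalescent. Since \eqref{eq:BS} has a density, distinct colours a.s.\ have distinct times.
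\end{proof}

\appendix

\section{The sufficientness postulate}\label{app:suff}

In this section we prove Proposition~\ref{prop:suff}. The first two steps concern a single row and are a version of the argument of \cite{Zabell}. The last step is specific to colourings. Write
\[
\Pb(R_{1,n+2}=c\mid\Fi_{n+1})=g_n\big(d_{n+1}(1,c)\big),\qquad n\ge1.
\]
The first row defines an exchangeable partition in which, after $n$ observations, a block of size $d$ receives the next observation with probability $g_n(d)$.

With positive probability this partition has an infinite block, and it a.s.\ has infinitely many blocks. By exchangeability, every finite partition with at most one block of size larger than $1$ has positive probability. So $g_n(d)>0$ for $1\le d\le n$. A new block can always appear, so all finite partitions have positive probability. Since the next two observations are equally likely to have a given colour,
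\begin{equation}\label{eq:mart}
g_n(d)=g_n(d)\,g_{n+1}(d+1)+(1-g_n(d))\,g_{n+1}(d).
\end{equation}

\paragraph{The case $1\le d<n$.} Consider two blocks of sizes $d$ and $1$, and let the next two observations join them in either order. This gives $g_n(d)g_{n+1}(1)=g_n(1)g_{n+1}(d)$. Hence $g_n(d)=u(d)/v_n$, where $v_n=1/g_n(1)$ and $u(1)=1$. Now \eqref{eq:mart} reads
\[
v_{n+1}-v_n=u(d+1)-u(d),\qquad1\le d<n,
\]
so both sides equal a constant $\gamma$. The partition into singletons gives $v_n\ge n$, whence $\gamma\ge1$. Therefore $g_n(d)=(d-\alpha)/(n+\theta)$, with $\alpha=1-1/\gamma\in[0,1)$ and some real $\theta$.

\paragraph{The case $d=n$.} Let $q_n$ be the probability that the second block first appears at observation $n+1$. By exchangeability,
\[
q_{n+1}=q_n\,g_{n+1}(n)=q_n\,\frac{n-\alpha}{n+1+\theta},\qquad\sum_{n\ge1}q_n=1.
\]
The convergence of the series forces $\theta>-\alpha$. These two relations determine $(q_n)$, and hence $g_n(n)$. They also hold for the $(\alpha,\theta)$ Chinese restaurant process, so $g_n(n)=(n-\alpha)/(n+\theta)$.

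\paragraph{The case $d=0$.} Suppose that, for some $n$, a colour of $R^{n+1}$ is absent from the first row with positive probability, and that $g_n(0)>0$. Then \eqref{eq:mart} holds with $d=0$. It shows that $g_n(0)<1$ and $g_{n+1}(0)>0$, so the same assumptions hold at time $n+1$. With $z_n=(n+\theta)g_n(0)$, and since $\alpha\ge0$, it also gives
\[
z_n\le\Big(1-\frac{z_n}{n+\theta}\Big)z_{n+1},\qquad\text{that is,}\qquad\frac1{z_{n+1}}\le\frac1{z_n}-\frac1{n+\theta}.
\]
As for \eqref{eq:blowup}, this cannot hold at all later times. So a colour of $R^{n+1}$ that is absent from the first row has probability zero of appearing in it at the next step, and \eqref{eq:rule} is proved. \qed

\end{document}
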